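\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\al}{\alpha}
\newcommand{\vp}{\varphi}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\bH}{\mathbf H}
\newcommand{\bD}{\mathbf D}
\newcommand{\bd}{\boldsymbol\partial}
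\newcommand{\bn}{\mathbf n}
\newcommand{\fr}{\mathrm{fr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Overturning from small steepness]{Overturning of two-dimensional gravity water waves from arbitrarily small initial steepness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that gravity waves on deep water can overturn however small their initial slope and velocity are. For every $\gamma<1/4$ there are smooth data, arbitrarily close to rest with the surface measured in $C^{1+\gamma}$ and the velocity in $C^{1/2+\gamma}$, for which the tangent to the surface turns through any prescribed angle in unit time. The same holds near every smooth solution. In the limit we obtain small H\"older solutions which roll up infinitely many times in finite time. We work in holomorphic coordinates and focus a sequence of wave packets, each riding on the previous ones. The packets are built by lifting the fast phase to a circle, on which the Hilbert transform is explicit. They are controlled by quasilinear energy estimates whose constants involve only scale invariant bounds for the underlying wave.
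\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study an incompressible, irrotational fluid of infinite depth in two dimensions, moving under gravity below a free surface without surface tension. Two kinds of behavior are known rigorously. Waves which are small in high order weighted Sobolev norms disperse, and stay nearly flat forever. Waves which start with an almost vertical tangent can overturn. Between them lies a basic question about wave breaking: \emph{can a wave whose initial steepness and velocity are arbitrarily small overturn?} Breaking waves are produced from gentle ones in wave tanks by dispersive focusing \cite{RM}. The obstacle to a proof is that one has to follow a solution from the nearly linear regime all the way to a vertical tangent.

We use the same coordinates as the work of Ifrim, Wilkening and Zhao \cite{IWZ} on spatially quasiperiodic waves, which builds on the holomorphic formulation of Hunter, Ifrim and Tataru \cite{HIT}. There the phases of a wave are treated as independent variables on a torus. The Dirichlet--Neumann map then reduces to a Hilbert transform whose symbol is the sign of a linear function of the frequencies, whatever the size of the wave. The dynamics is controlled by a weighted energy for the linearized equation.

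In this paper we use such an energy, and a two-scale expansion which resembles their lift to the torus, to answer the question affirmatively. We apply them to a short wave packet riding on a large wave, which may already be overturned. The packet starts with negligible steepness, focuses, and rotates the tangent by a small angle. The main point is that this angle depends only on scale invariant bounds for the large wave, and not on its higher norms. The step can therefore be repeated, and the angles add up.

\subsection{Prior work}
Local well-posedness for large smooth data is due to Wu \cite{Wu97}. Small, smooth and localized data give almost global \cite{Wu09,HIT} and in fact global \cite{IP,AD,IT} solutions, whose slope stays small. Ai, Ifrim and Tataru \cite{AIT} control the energy of waves of small slope by a pointwise norm one quarter of a derivative above scaling. The long time result in \cite{WuQ} allows the initial slope to be large.

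Castro, C\'ordoba, Fefferman, Gancedo and L\'opez-Fern\'andez \cite{CCFGL} proved that a graph can turn over. Splash singularities were constructed in \cite{CCFGG,CS}. These proofs solve the equations for a short time from a configuration which already has a vertical tangent or a self-contact, so the data are close to that configuration. Overturning quasiperiodic waves were computed in \cite{WZ}. The rigorous results on wave packets \cite{TW} and on the formation of rogue waves \cite{BGMS} concern solutions whose slope remains small. To our knowledge, overturning has not previously been proved for any data of small slope.

Several further ingredients have a history. Loss of pointwise regularity through dispersive focusing is studied, also for linearized water waves, by Bona and Saut \cite{BS}. The formal theory of short waves on long waves and of two-scale expansions goes back to \cite{LHS,Wh}. The logarithmic phase of our packets is the one familiar from modified wave operators \cite{Oz}. Overcoming the growth of errors by a high order approximation is the method of Grenier \cite{Gr}. Constructions which add one scale at a time were used for the Euler equations without a free surface in \cite{BL,CMZ}.

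\subsection{Water waves in holomorphic coordinates}
Let $H$ be the Hilbert transform, with symbol $-i\operatorname{sgn}\xi$. Put $|\pa|=H\pa_\al$, $P=\frac12(I-iH)$ and $\bar P=I-P$. A function on $\R$ is called \emph{holomorphic} if its Fourier transform is supported in $(-\infty,0]$.

The surface is parametrized by the trace $Z=\al+W$ of a conformal map from the lower half-plane onto the fluid, and $Q$ is the trace of the complex potential. Both $W$ and $Q$ are holomorphic. With gravity equal to one, the equations are \cite{HIT}
\begin{equation}\label{ww}
Z_t+FZ_\al=0,\qquad Q_t+FQ_\al-iW+P[|R|^2]=0,
\end{equation}
where
\[
S=1/Z_\al,\qquad R=SQ_\al,\qquad F=P[R\bar S-\bar RS].
\]
The fluid velocity on the surface is $\bar R$. We also use the real functions
\begin{equation}\label{aux}
\begin{gathered}
b=2\Re P[R\bar S]=F+\bar RS,\qquad a=2\Im P[R\bar R_\al],\qquad g=(1+a)|S|^2,\\
M=2\Re(R_\al\bar S)-b_\al=2\Re P[S\bar R_\al-R\bar S_\al].
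\end{gathered}
\end{equation}
For holomorphic $R$ one has $a\ge0$, see \cite{Wu97,HIT}. In terms of the material derivative $D=\pa_t+b\pa_\al$, the system \eqref{ww} and its $\al$-derivative give
\begin{equation}\label{wwd}
DZ=\bar R,\qquad DS=|S|^2R_\al-SM,\qquad DR=i-i(1+a)S .
\end{equation}
The equations are invariant under the scaling
\begin{equation}\label{scale}
(W,Q)\mapsto\big(h^{-2}W(h^2\al,ht),\ h^{-3}Q(h^2\al,ht)\big).
\end{equation}

\subsection{Function spaces}
A \emph{smooth state} on a compact time interval $I$ is a pair $U=(W,Q)$ such that $W$, $Q$ and a branch of $\log Z_\al$ are holomorphic and belong to $C^\infty(I;H^\infty(\R))$. Its \emph{tangent angle} is
\[
\vartheta=\Im\log Z_\al .
\]
This function is continuous and tends to zero at infinity. If it exceeds $\pi/2$ somewhere, the surface is not a graph.

A \emph{smooth solution} is a smooth state which solves \eqref{ww}. It is \emph{regular} if in addition
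\begin{equation}\label{chord}
\inf_{t\in I,\ \al\ne\al'}\frac{|Z(\al,t)-Z(\al',t)|}{|\al-\al'|}>0 .
\end{equation}
Then the surface does not touch itself, and we have a solution of the free boundary Euler equations.

We use the following form of \cite[Theorem 1]{HIT}. A smooth state given at one time launches a unique smooth solution, which continues as long as $\|(W_\al,R)\|_{H^2\times H^{5/2}}+\|S\|_{L^\infty}$ stays bounded. That theorem is stated for $(W_\al,R)$, and $(W,Q)$ is recovered by integrating \eqref{ww} in time.

At a fixed time we compare two states by means of
\begin{align*}
d(U,U')&=\|W-W'\|_{H^1}+\|Q-Q'\|_{H^1}+\|\log Z_\al-\log Z'_\al\|_{L^2},\\
d_\gamma(U,U')&=\|\log Z_\al-\log Z'_\al\|_{C^\gamma}+\|R-R'\|_{C^{1/2+\gamma}} .
\end{align*}
The H\"older norms are inhomogeneous. The distance $d_\gamma$ is $\gamma$ derivatives above scaling.

\subsection{The control parameter}
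Our constants will depend on a solution only through
\[
K(U)=\sup_{\al,t}\big(|S|+|S|^{-1}+a\big).
\]
This quantity is invariant under \eqref{scale}. It places no restriction on $\vartheta$.

\subsection{The main results}
The first result says that any regular solution can be made to overturn, at a chosen place and time, by an arbitrarily small change of the data.

\begin{theorem}\label{t:main}
Let $U_0$ be a regular solution on $[0,T]$. Let $\al_0\in\R$, $0<\gamma<\frac14$, $\Theta>0$ and $0<\delta<T$. Then there are $T'\in(T-\delta,T)$, a regular solution $U$ on $[0,T']$, and a point $\al$ with $|\al-\al_0|<\delta$, such that
\[
\sup_{[0,T']}d(U,U_0)\le\delta,\qquad \sup_{[0,T-\delta]}d_\gamma(U,U_0)\le\delta,\qquad \vartheta(\al,T')\ge\Theta .
\]
\end{theorem}

For the fluid at rest this gives the following.

\begin{corollary}\label{c:small}
Let $\delta,\Theta>0$, $0<\gamma<\frac14$ and $j\in\mathbb N$.
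\begin{enumerate}
\item There is a regular solution whose data satisfy
\[
\|W\|_{C^{1+\gamma}}+\|R\|_{C^{1/2+\gamma}}+\|(W,Q)\|_{H^1}\le\delta
\]
and whose tangent angle reaches $\Theta$ before time $1$.
\item There is a regular solution whose data satisfy
\[
\|W_\al\|_{C^j}+\||\pa|^{1/2}R\|_{C^j}+\|R_\al\|_{C^j}\le\delta
\]
and whose tangent angle reaches $\Theta$ in finite time.
\end{enumerate}
\end{corollary}

Repeating the construction indefinitely produces a singularity.

\begin{theorem}\label{t:sing}
Let $\delta>0$ and $0<\gamma<\frac14$. There are $T_*\in(0,1)$ and a $C^1$ solution $U$ of \eqref{ww} on $\R\times[0,T_*)$ with the following properties. It is continuous in time with respect to $d$ and to every $d_{\gamma'}$ with $\gamma'<\frac14$, and it satisfies \eqref{chord} on compact subintervals. Moreover
\[
(d+d_\gamma)(U(0),0)\le\delta,\qquad \lim_{t\uparrow T_*}\ \sup_\al\vartheta(\al,t)=\infty .
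\]
\end{theorem}

\begin{remark}\rm
The exponent $\frac14$ is the number of derivatives lost by $e^{it|\pa|^{1/2}}$ in H\"older spaces. It is also the exponent in the control norm of \cite{AIT}. Our data are not small in the Sobolev norms of the global theory, and in Corollary~\ref{c:small}(2) we do not claim that the undifferentiated $W$ and $R$ are small. The surface overturns as a spiral spread over many scales, rather than as a single plunging jet. The solution in Theorem~\ref{t:sing} lies below the known well-posedness thresholds, and we do not assert that it is unique.
\end{remark}

\subsection{Outline of the proof}
We rescale so that the packet has unit wavelength and focuses at $t=0$. For $t<0$ it then has width $|t|$ and amplitude $|t|^{-1/2}$. Section~\ref{s:lp} sets up this scaling and the commutator bounds.

A direct energy estimate would let errors grow like $\exp(C|t|^{1/2})$. We reduce this to a power of $|t|$ which depends only on $K$. This is done for the linearized equation in Section~\ref{s:lin}, and for higher derivatives in Section~\ref{s:high}.

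Section~\ref{s:two} develops the calculus of lifted functions. In Section~\ref{s:packet} we use it to build packets with error $|t|^{-N}$ for any $N$. Theorem~\ref{t:main} and Corollary~\ref{c:small} are proved in Section~\ref{s:over}, and Theorem~\ref{t:sing} in Section~\ref{s:limit}.

\section{Littlewood--Paley and commutator bounds}\label{s:lp}

\subsection{Bounds on the line}

\begin{lemma}\label{l:hankel}
Let $G,G'$ be holomorphic, let $j,l\ge0$ be integers, and let $s\ge0$. Then
\begin{align}
\|P[f\bar G]\|_{H^j}+\|\bar P[fG]\|_{H^j}&\lesssim\|f\|_{W^{j+l+1,\infty}}\|G\|_{H^{-l}},\label{h1}\\
\Big|\int fGG'\,d\al\Big|&\lesssim\|f\|_{W^{5,\infty}}\|G\|_{H^{-2}}\|G'\|_{H^{-2}},\label{h2}\\
\|P[f\bar G]\|_{H^s}&\lesssim\|f\|_{H^s}\|G\|_{H^1}.\label{h3}
\end{align}
For real $f$ and $\vp$ we also have
\begin{equation}\label{h4}
\Big|\int f\vp_\al|\pa|\vp\,d\al\Big|\lesssim\|f_\al\|_{L^\infty}\||\pa|^{1/2}\vp\|_{L^2}^2 .
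\end{equation}
\end{lemma}

\begin{proof}
In $P[f\bar G]$, both the output frequency and the frequency of $G$ are no larger in size than the frequency of $f$. Young's inequality then gives \eqref{h3}. Let $f=\sum_{\lambda\ge1}f_\lambda$ be an inhomogeneous dyadic decomposition. The same observation gives
\[
\|P[f_\lambda\bar G]\|_{H^j}\lesssim\lambda^{j+l}\|f_\lambda\|_{L^\infty}\|G\|_{H^{-l}} .
\]
Summation and conjugation yield \eqref{h1}, and \eqref{h2} follows by duality.

For \eqref{h4}, we vary the identity $\int\vp|\pa|\vp=\frac1{2\pi}\iint\frac{(\vp(\al)-\vp(\al'))^2}{(\al-\al')^2}$ in the direction $f\vp_\al$ and integrate by parts. This gives
\[
2\int f\vp_\al|\pa|\vp=\frac1{2\pi}\iint\Big(2\frac{f(\al)-f(\al')}{\al-\al'}-f_\al(\al)-f_\al(\al')\Big)\frac{(\vp(\al)-\vp(\al'))^2}{(\al-\al')^2}.\qedhere
\]
\end{proof}

\subsection{The rescaled background}\label{ss:back}
Until the end of Section~\ref{s:packet} we fix a smooth solution on $[-T,0]$ whose control parameter is at most $K$. We denote by $U_0$ its image under \eqref{scale}, with $h$ small. The associated quantities are $S_0,R_0,b_0,D_0$, and so on. We work on the interval
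\[
I=[-T/h,-L],\qquad\text{and write}\qquad \ep=\ep(t)=1/|t| .
\]
Here $L$ is a large number, independent of $h$.

The dependence of the constants is essential, and we use three conventions.
\begin{itemize}
\item Implicit constants depend only on $K$ and on the indices in the inequality. Constants $C_N$ may also depend on an accuracy parameter $N$.
\item Constants $C_*$ may depend on $T$ and on any norm of the unscaled solution. No constant depends on $h$ or $L$.
\item Each inequality is asserted for $h$ below a threshold which may depend on everything else.
\end{itemize}

Since $h|t|\le T$, we have $C_*h|t|\le C_*T^{1-\eta}h^\eta|t|^\eta$ for $0<\eta<1$. We also have $e^{C_*h|t|}\le1+C_*'h|t|$. Thus the constants $C_*$ can be absorbed at the price of a small power of $\ep$:
\begin{equation}\label{absorb}
e^{C_*h|t|}\lesssim\ep^{-\eta},\qquad C_*h\lesssim\ep^{1-\eta}.
\end{equation}
Where no loss can be afforded we use instead
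\[
\mu=\ep+C_*h ,
\]
with one fixed, sufficiently large $C_*$. It dominates any finite list of quantities of the form $(1+C'_*h|t|)^j\ep$. Note that $\mu$ is small when $L$ is large and $h$ is small.

By scaling,
\begin{equation}\label{back}
\begin{aligned}
|\pa_\al^jD_0^i(S_0,S_0^{-1},a_0,g_0)|&\le C_*h^{i+2j}\qquad(i+j\ge1),\\
|\pa_\al^jD_0^i(b_{0,\al},R_{0,\al})|&\le C_*h^{1+i+2j}.
\end{aligned}
\end{equation}
The functions $b_0$ and $R_0$ themselves have size $C_*/h$. They enter through commutators. Let $\mathsf T$ be one of
\[
[D_0,P]=[b_0,P]\pa_\al,\qquad [R_0,P]\pa_\al,\qquad [g_0,P]\pa_\al .
\]
We have $[f,P]=\bar PfP-Pf\bar P$. So before scaling, \eqref{h1} shows that $\mathsf T$ and its time derivatives map every $H^{-l}$ to every $H^j$. The same is then true of the $i$-fold commutator $\mathsf T_i$ of $\mathsf T$ with $D_0$. After scaling this reads
\begin{equation}\label{smooth}
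\|\pa_\al^j\mathsf T_if\|_{L^2}\le C_*h^{1+i+2j}\|\langle h^{-2}|\pa|\rangle^{-l}f\|_{L^2}\le C_*h^{1+i+2j}\|f\|_{H^{-l}} .
\end{equation}

\section{Energy estimates for the linearized equation}\label{s:lin}

\subsection{Defects and differences}
The kinematic and dynamic defects of a smooth state are
\[
\cK=\Im(\bar Z_\al Z_t+Q_\al),\qquad \cP=\Re(Q_t-RZ_t)+\tfrac12|R|^2+\Im W .
\]
They do not change if a real multiple of $\pa_\al$ is added to $\pa_t$.

\begin{lemma}\label{l:defect}
A smooth state solves \eqref{ww} if and only if $\cK=\cP=0$. In general, put
\[
e=2iZ_\al P[|S|^2\cK],\qquad e'=S\big(2P\cP_\al+R_\al e\big).
\]
Then
\begin{equation}\label{wwe}
DZ=\bar R+e,\qquad DS=|S|^2R_\al-SM-S^2e_\al,\qquad DR=i-i(1+a)S+e' .
\end{equation}
\end{lemma}

\begin{proof}
The function $SZ_t+F$ is holomorphic, lies in $L^2$, and has imaginary part $|S|^2\cK$. The function $Q_t-RZ_t-iW+P[|R|^2]$ is holomorphic, lies in $L^2$, and has real part $\cP$. Hence the left sides of \eqref{ww} are $e$ and $R\,e+2P\cP$. Inserting these errors in $S_t=-S^2Z_{\al t}$ and $R_t=S(Q_{\al t}-RZ_{\al t})$ turns \eqref{wwd} into \eqref{wwe}.
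\end{proof}

To compare a state $U$ with a state $U_1$ we use the variables
\begin{equation}\label{good}
\begin{gathered}
w=W-W_1,\qquad r=Q-Q_1-R_1w,\qquad n=\Im(\bar Z_{1,\al}w),\qquad \vp=\Re r,\\
s=S-S_1=-SS_1w_\al,\qquad \rho=R-R_1=S(r_\al+R_{1,\al}w).
\end{gathered}
\end{equation}
The real pair $(n,\vp)$ determines the others, since
\begin{equation}\label{recover}
w=Z_{1,\al}(H+i)(|S_1|^2n),\qquad r=(1-iH)\vp .
\end{equation}

\begin{lemma}\label{l:diff}
The defects of $U$ and $U_1$ satisfy
\begin{align*}
\cK-\cK_1&=D_1n+b_{1,\al}n-|\pa|\vp+\Im(\bar w_\al D_1w)+\Im(\bar w_\al e_1-w\bar e_{1,\al}),\\
\cP-\cP_1&=D_1\vp+g_1n-\Re(\rho D_1w)+\tfrac12|\rho|^2+\Re(we_1'-\rho e_1).
\end{align*}
\end{lemma}

\begin{proof}
We compute all defects with $D_1$ in place of $\pa_t$. Then
\[
\cK-\cK_1=\Im\big(\bar Z_{1,\al}D_1w+\bar w_\al(\bar R_1+e_1)+\bar w_\al D_1w+R_{1,\al}w+R_1w_\al+r_\al\big).
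\]
The two terms with undifferentiated $R_1$ cancel, and $\Im r_\al=-|\pa|\vp$. Differentiating $D_1Z_1=\bar R_1+e_1$ gives
\[
D_1n+b_{1,\al}n=\Im\big(\bar Z_{1,\al}D_1w+w(R_{1,\al}+\bar e_{1,\al})\big).
\]
This proves the first identity. Next,
\[
\cP-\cP_1=\Re\big(wD_1R_1+D_1r-\rho D_1Z_1-\rho D_1w+\bar R_1\rho\big)+\tfrac12|\rho|^2+\Im w .
\]
We insert \eqref{wwe} and use $(1+a_1)\Im(S_1w)=g_1n$.
\end{proof}

The linear part in Lemma~\ref{l:diff} is the conformal version of the classical linearized system \cite{BHL,La}.

\subsection{Admissible approximate solutions}
We write $f=O(\mu^q)$ if $|\pa_\al^jD_0^if|\lesssim\mu^q$ for $i+j\le20$. The constant here depends on $K$ alone, and in particular not on $N$.

\begin{definition}\label{d:adm}
A smooth state $U_1$ on $I$ is admissible of order $N$ if there is $\beta\in C^\infty(I;H^\infty)$ such that
\begin{gather}
S_1-S_0,\quad Z_{1,\al}-Z_{0,\al},\quad R_1-R_0,\quad \beta\ =\ O(\mu^{1/2}),\label{A1}\\
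b_1-b_0-\beta-\bar\beta,\quad a_1-a_0,\quad M_1,\quad P\beta,\quad D_0^2\beta-ig_0\beta_\al\ =\ O(\mu),\label{A2}\\
\|(\cK_1,\cP_1)\|_{H^{20}}\le C_N\ep^N.\label{A3}
\end{gather}
\end{definition}

In the rest of this section and in the next, $U_1$ is admissible of order $N\ge51$. We take $L$ large depending on $K$ and $C_N$, and $U$ is a smooth solution on a subinterval of $I$. Put $m=10$ and, in the notation \eqref{good},
\begin{gather*}
X_0=\|w\|_{L^2}+\||\pa|^{1/2}r\|_{L^2},\qquad X_-=\|w\|_{H^{m+1/2}}+\|\rho\|_{H^m},\\
X=X_0+\|w\|_{H^{m+1}}+\|\rho\|_{H^{m+1/2}} .
\end{gather*}
We make the bootstrap assumption
\begin{equation}\label{boot}
X\le\ep^{24}.
\end{equation}
Then $\|s\|_{H^j}\approx\|w_\al\|_{H^j}$ for real $j\in[1,m]$, and $\|\rho\|_{H^{-1}}\lesssim X_0$. By interpolation,
\begin{equation}\label{interp}
X_-\lesssim X_0^{1/23}X^{22/23}.
\end{equation}
By \eqref{A3} we also have $\|(e_1,e_1')\|_{H^{19}}\le C_N\ep^N$. We write $\Delta b=b-b_1$, and similarly $\Delta a$ and $\Delta M$.

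\begin{lemma}\label{l:coef}
We have
\begin{multline*}
\|\Delta b-2\Re(\bar S_1\rho)\|_{H^{m+1/2}}+\|\Delta a-2\Im(\bar R_{1,\al}\rho)\|_{H^{m+1/2}}\\
+\|\Delta M-2\Re(\bar R_{1,\al}s)\|_{H^m}\lesssim X_-+X^2 .
\end{multline*}
\end{lemma}

\begin{proof}
By \eqref{aux},
\begin{gather*}
\Delta b=2\Re P[\rho\bar S+R_1\bar s],\qquad \Delta a=2\Im P[\rho\bar R_\al+R_1\bar\rho_\al],\\
\Delta M=2\Re P[s\bar R_\al+S_1\bar\rho_\al-\rho\bar S_\al-R_1\bar s_\al].
\end{gather*}
We substitute $S=S_1+s$ and $R=R_1+\rho$. The terms quadratic in $(s,\rho)$ are bounded by $X^2$, by \eqref{h3}.

In the linear terms containing $s$ or $\rho$ unconjugated, \eqref{h1} allows us to drop $P$. This gives the three main terms, together with $\rho\bar S_{1,\al}$, which is bounded in $H^m$ by $X_-$.

The linear terms containing $\bar s$ or $\bar\rho$ are bounded in $H^{m+1}$ by $X_-$. This follows from \eqref{h1}, except for the contribution of the large part $R_0$ of $R_1$. For that part, $P[R_0\bar G_\al]=-[R_0,P]\pa_\al\bar G$ is covered by \eqref{smooth} whenever $G$ is holomorphic. There remains $P[R_0\bar s]$. Its derivative is $P[R_{0,\al}\bar s]+P[R_0\bar s_\al]$, which is of the types just treated. Since $SS_1$ is bounded and holomorphic,
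\[
P[R_0\bar s]=-P\big[\bar S\bar S_1P[R_0\bar w_\al]\big],
\]
and so its $L^2$ norm is at most $C_*h\|w\|_{L^2}$.
\end{proof}

\subsection{The modified energy}
As in \cite{HIT}, we remove the slowly decaying term in the energy identity by a cubic correction.

\begin{proposition}\label{p:low}
There is an energy $E_{lo}$ with the following properties.
\begin{enumerate}
\item Coercivity: $E_{lo}\approx X_0^2$.
\item Growth bound: $|\frac d{dt}E_{lo}|\lesssim\mu X_0^2+X_0\Phi$, where $\Phi=X^2+C_N\ep^N$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{wwe} we have $D_1w=\bar\rho-Z_\al\Delta b-e_1$. Hence Lemmas~\ref{l:diff} and \ref{l:coef} give
\begin{equation}\label{lin}
D_1n+b_{1,\al}n-|\pa|\vp=f,\qquad D_1\vp+g_1n=f',\qquad\|(f,f')\|_{H^1}\lesssim\Phi .
\end{equation}
Let $E=\int g_1n^2+\vp|\pa|\vp$. By \eqref{recover}, $E\approx X_0^2$. In this proof, $\simeq$ denotes equality up to terms bounded by a multiple of $\mu X_0^2+X_0\Phi$. From \eqref{lin},
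\[
\frac{dE}{dt}\simeq\int(D_1g_1-b_{1,\al}g_1)n^2-2\int b_1\vp_\al|\pa|\vp .
\]
By \eqref{wwe} and \eqref{aux},
\[
D_1\log g_1-b_{1,\al}=D_1\log(1+a_1)-M_1-2\Re(S_1e_{1,\al}),
\]
and this is $\lesssim\mu$ in size by \eqref{A2}.

In the second integral we may replace $b_1$ by $\beta+\bar\beta$, by \eqref{h4} and \eqref{A2}. We have $-2\vp_\al|\pa|\vp=\Im r_\al^2$. Also $\int\bar\beta r_\al^2=\int\overline{P\beta}\,r_\al^2\simeq0$ by \eqref{h2}. Therefore
\begin{equation}\label{bad}
\frac{dE}{dt}\simeq\Im\int\beta r_\al^2 .
\end{equation}

To cancel this term, put $\bn=2Pn$ and
\[
C=\int\beta r_\al\bn+\tfrac i2(D_0\beta)\bn^2 .
\]
By \eqref{h2}, $|C|\lesssim\mu^{1/2}X_0^2$. Applying $2P$ to \eqref{lin} gives
\[
D_0\bn=ir_\al+G,\qquad D_0r_\al=-g_0\bn_\al+G',
\]
where
\begin{align*}
G&=2P\big[f-b_{0,\al}n-((b_1-b_0)n)_\al\big]+2[D_0,P]n,\\
G'&=2P\big[f'_\al-b_{0,\al}\vp_\al-g_{0,\al}n-\big((b_1-b_0)\vp_\al+(g_1-g_0)n\big)_\al\big]\\
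&\qquad+2[D_0,P]\vp_\al+2[g_0,P]n_\al .
\end{align*}
The projected terms are holomorphic and are bounded in $H^{-2}$ by $\mu^{1/2}X_0+\Phi$. The commutators are bounded in $H^2$ by $\mu X_0$, by \eqref{smooth}. In $dC/dt$ these terms are multiplied by $\beta$ or $D_0\beta$, so they are acceptable, by \eqref{h2} and by duality respectively. The same holds for the term with $b_{0,\al}$ which arises when $\pa_t$ is replaced by $D_0$ under the integral.

The two terms containing $(D_0\beta)r_\al\bn$ cancel. After one integration by parts we are left with
\[
\frac{dC}{dt}\simeq i\int\beta r_\al^2+\frac12\int\big((g_0\beta)_\al+iD_0^2\beta\big)\bn^2\simeq i\int\beta r_\al^2 ,
\]
where we used \eqref{A2}. In view of \eqref{bad}, we may take $E_{lo}=E+\Re C$.
\end{proof}

\section{Higher order energy estimates}\label{s:high}

At top order we can allow errors with coefficients of size one, provided that they gain half a derivative.

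\begin{proposition}\label{p:high}
There is an energy $E_{hi}$ with the following properties.
\begin{enumerate}
\item Coercivity: $E_{hi}+CX_0^2\approx X^2$ for some $C=C(K)$.
\item Growth bound: $|\frac d{dt}E_{hi}|\lesssim X\Psi$, where $\Psi=\mu X+X_-+C_N\ep^N$.
\end{enumerate}
\end{proposition}

\begin{proof}
Subtracting the equations \eqref{wwe} for $U_1$ from \eqref{wwd} gives
\begin{equation}\label{srho}
\begin{aligned}
Ds-|S|^2\rho_\al&=-S_{1,\al}\Delta b+(|S|^2-|S_1|^2)R_{1,\al}-M_1s-S\Delta M+S_1^2e_{1,\al},\\
D\rho+i(1+a)s&=-R_{1,\al}\Delta b-iS_1\Delta a-e_1' .
\end{aligned}
\end{equation}
Put $\sigma=b_{1,\al}$ and $\sigma'=2\Im(\bar S_1R_{1,\al})$. We insert Lemma~\ref{l:coef}, noting that $X^2\le\mu X$. The terms with $\bar s$ cancel in the first line, and those with $\bar\rho$ cancel in the second. Since $2\Re(\bar S_1R_{1,\al})=\sigma+M_1$, the right sides are $i\sigma's$ and $-\sigma\rho$, up to errors of size $\Psi$ in $H^m$ and $H^{m+1/2}$ respectively.

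Let $u=\pa_\al^ms$ and $v=\pa_\al^m\rho$. Then
\begin{equation}\label{uv}
\begin{aligned}
Du&=|S|^2v_\al-m\sigma u+i\sigma'u+f,&\qquad \|f\|_{L^2}&\lesssim\Psi,\\
Dv&=-i(1+a)u-(m+1)\sigma v+f',&\qquad \|f'\|_{H^{1/2}}&\lesssim\Psi .
\end{aligned}
\end{equation}
Indeed, commuting $\pa_\al^m$ with $b_1\pa_\al$ gives $m\sigma\pa_\al^m$ and terms bounded by $X_-$. Commuting it with $\Delta b\,\pa_\al$ gives terms bounded by $X^2$. Finally $[\pa_\al^m,|S|^2]\rho_\al$ in $L^2$ and $[\pa_\al^m,a]s$ in $H^{1/2}$ are bounded by $X_-$.

We next claim that
\begin{equation}\label{weights}
\|D\log|S|^2-\sigma\|_{W^{1,\infty}}+\|b_\al-\sigma\|_{W^{1,\infty}}+\|Da\|_{L^\infty}\lesssim\mu .
\end{equation}
The first two bounds follow from $D\log|S|^2=b_\al-M$, \eqref{A2} and Lemma~\ref{l:coef}. For the third, write
\[
Da=D_0a_1+(b-b_0)a_\al+D_0\Delta a .
\]
The first two terms are $\lesssim\mu$ by \eqref{back}, \eqref{A2} and Lemma~\ref{l:coef}. For the last one we use
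\[
\Delta a=2\Im\big(P[\rho\bar R_\al+(R_1-R_0)\bar\rho_\al]-[R_0,P]\pa_\al\bar\rho\big).
\]
By \eqref{srho}, $\|D_0\rho\|_{H^3}\lesssim X+C_N\ep^N$. Commuting $D_0$ through by means of \eqref{smooth}, we obtain $\|D_0\Delta a\|_{H^1}\lesssim X+C_N\ep^N\lesssim\mu$. This proves \eqref{weights}.

Consider the densities
\[
\mathfrak e_1=(1+a)|S|^{4m}|u|^2,\qquad \mathfrak e_2=|S|^{4m+2}\Re(iv_\al\bar v),\qquad \mathfrak e_3=\sigma|S|^{4m}\Re(iu\bar v),
\]
and let $Y=2\Re\int(1+a)|S|^{4m+2}v_\al\bar u$. Up to errors of size $X\Psi$, \eqref{uv} and \eqref{weights} give
\begin{align*}
\frac d{dt}\int\mathfrak e_1&=Y+\big(2m+1-2m\big)\int\sigma\mathfrak e_1,\\
\frac d{dt}\int\mathfrak e_2&=\Re\int\big(D|S|^{4m+2}\big)iv_\al\bar v+2i|S|^{4m+2}v_\al\overline{Dv}\\
&=-Y+\big(2m+1-2(m+1)\big)\int\sigma\mathfrak e_2,\\
\frac d{dt}\int\mathfrak e_3&=\int\sigma\mathfrak e_2-\int\sigma\mathfrak e_1 .
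\end{align*}
Here we used two facts. Integrals of $u\bar v$ or $|v|^2$ against bounded coefficients are $\lesssim XX_-$, and Lipschitz functions are multipliers on $H^{1/2}$. The three right sides add up to zero. Hence $E_{hi}=\int\mathfrak e_1+\mathfrak e_2+\mathfrak e_3$ satisfies the growth bound.

For coercivity, put $\tilde v=|S|^{2m+1}v$. Then
\[
\int\mathfrak e_2=\||\pa|^{1/2}\tilde v\|_{L^2}^2-2\||\pa|^{1/2}\bar P\tilde v\|_{L^2}^2 .
\]
The last term is $\lesssim X_-^2$ by \eqref{h1}. Also $|\int\mathfrak e_3|\lesssim XX_-$. The claim follows from \eqref{interp} and Young's inequality.
\end{proof}

\begin{proposition}\label{p:stab}
There is $N=N(K)$ with the following property. Let $U_1$ be admissible of order $N$, let $L$ be large depending on $K$ and $C_N$, and let $h$ be small. Then the solution $U$ which equals $U_1$ at $t=-T/h$ exists on all of $I$ and satisfies $X\le\ep^{24}$.
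\end{proposition}

\begin{proof}
As long as \eqref{boot} holds, put
\[
\mathbf E=E_{hi}+\ep^{-46}E_{lo}\approx X^2+\ep^{-46}X_0^2 .
\]
By \eqref{interp} and \eqref{boot},
\[
XX_-\lesssim\ep X^2+\ep^{-45}X_0^2\lesssim\ep\mathbf E,\qquad \ep^{-46}X_0X^2\lesssim\ep\mathbf E .
\]
The weight $\ep^{-46}$ decreases in time. So Propositions~\ref{p:low} and \ref{p:high} give
\[
\frac{d\mathbf E}{dt}\le C_0\mu\mathbf E+C_N\ep^{2N-47},
\]
where $C_0$ depends only on $K$. For $t'<t$, \eqref{absorb} yields
\[
\exp\int_{t'}^tC_0\mu\lesssim(|t'|/|t|)^{C_0}|t'| .
\]
Fix $N\ge51$ with $2N>C_0+50$. Since $\mathbf E$ vanishes initially, Gronwall's inequality gives $\mathbf E\le C_N\ep^{2N-49}$. For large $L$ this improves \eqref{boot}. The proposition follows by continuity and the continuation criterion.
\end{proof}

\section{The Hilbert transform on lifted functions}\label{s:two}

\subsection{The focusing phase}
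Let $\al=\Gamma(x,t)$ be the flow of $b_0$, with $\Gamma(x,0)=x$. In the coordinates $(x,t)$ we have $D_0=\pa_t$. Define
\[
\tau(t)=\int_0^t(g_0/\Gamma_x)^{1/2}\big|_{x=0}\,dt',\qquad y=\frac{2x}{\tau},\qquad \psi=-\frac{\tau^2}{4x}.
\]
The packet will be supported in the cone $\cC=\{1\le y\le2\}$. There its wave number, frequency and phase speed are
\[
k=\psi_\al=\frac1{y^2\Gamma_x},\qquad \omega=-D_0\psi=\frac{\tau'}y,\qquad c=\frac\omega k=\tau'y\Gamma_x .
\]

Each of $\Gamma_x$, $\tau'$, $\tau/t$ and their reciprocals differs on $\cC$ from its value at the origin by at most $C_*h|t|$. Together with \eqref{back}, this shows that on $\cC$
\begin{equation}\label{symb}
|\pa_\al^jD_0^if|\lesssim(1+C_*h|t|)\ep^{i+j}\qquad\text{for } f=y,\ k^{\pm1},\ \omega^{\pm1},\ c^{\pm1}.
\end{equation}
The function $g_0-\omega c=\Gamma_x(g_0/\Gamma_x-\tau'^2)$ vanishes at $x=0$. So on $\cC$ it has size $C_*h^2|t|$, and the dispersion relation holds approximately:
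\begin{equation}\label{disp}
|\pa_\al^jD_0^i(g_0-\omega c)|\le C_*h^{1+i+j}.
\end{equation}

We introduce the derivative along rays and the spreading factor
\[
V=D_0+\tfrac c2\pa_\al,\qquad \Lambda=(c\Gamma_x|\tau|)^{-1/2}.
\]
Direct differentiation gives
\begin{equation}\label{spread}
Vy=0,\qquad -2V\log\Lambda=b_{0,\al}+c_\al+D_0c/c .
\end{equation}

\subsection{Profiles}
A \emph{profile} is a smooth function $f(\theta,\al,t)$ which is $2\pi$-periodic in $\theta$, and independent of $\theta$ outside $\cC$. We write $\langle f\rangle$ for its mean in $\theta$, and $f_l$ for its Fourier coefficients in $\theta$. It represents the function $f^\flat=f(\psi,\al,t)$ on the line. The lifted operators are
\[
\bd=\pa_\al+k\pa_\theta,\qquad \bD=D_0-\omega\pa_\theta,\qquad \bH f=H_\theta f+H\langle f\rangle,
\]
where $H_\theta e^{il\theta}=-i\operatorname{sgn}(l)e^{il\theta}$. The operator $\bH$ is the quasiperiodic Hilbert transform of \cite{WZ,IWZ}, in the limit where one wave number is much smaller than the other. It commutes with $\bd$. By the chain rule, $\pa_\al f^\flat=(\bd f)^\flat$ and $D_0f^\flat=(\bD f)^\flat$.

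We say that $f$ has \emph{order $p$}, and write $f\in\cO^p$, if
\[
\sup_\theta\|\pa_\theta^l\pa_\al^jD_0^if\|_{L^2_\al}\lesssim\ep^{p-\frac12+j+\frac i2-\eta}\qquad\text{for all } i,j,l\ge0,\ \eta>0 .
\]
A profile which has every order is called \emph{negligible}. By \eqref{absorb}, \eqref{back}, \eqref{smooth}, \eqref{symb} and \eqref{disp}, the following rules hold, with constants depending on the background only through $K$.
\begin{enumerate}
\item[(a)] Order $p$ implies the pointwise bounds $\ep^{p+j+i/2-\eta}$ for the same derivatives. The converse holds for profiles supported in $\cC$. Orders add under multiplication.
\item[(b)] Multiplication by $S_0^{\pm1}$, $\bar S_0^{\pm1}$ or $g_0$ preserves the order. So does multiplication by $k^{\pm1},\omega^{\pm1},c^{\pm1}$, for profiles supported in $\cC$. Multiplication by an $\al$- or $D_0$-derivative of one of these functions raises the order by $1$. The same is true for $b_{0,\al}$, $R_{0,\al}$ and $g_0-\omega c$.
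\item[(c)] The operator $\bH$ preserves the order, $D_0$ raises it by $\frac12$, and $\pa_\al$ and $[D_0,\bH]$ raise it by $1$.
\end{enumerate}
The small gain for $D_0$ accommodates the long waves radiated by the packet, which have wave number $\ep$ and frequency $\ep^{1/2}$.

\begin{lemma}\label{l:hilbert}
If $f\in\cO^p$ for some $p$, then $Hf^\flat-(\bH f)^\flat$ is negligible.
\end{lemma}

\begin{proof}
The mean of $f$ contributes nothing. By symmetry it suffices to consider $G=f_le^{il\psi}$ with $l\ge1$, whose contribution is $2iPG$.

Let $k_-(t)$ be the minimum of $k$ on $\cC$ at time $t$. For $\xi\le k_-/2$ we have $lk-\xi\gtrsim\ep^\eta(l+|\xi|)$. Each integration by parts in $\hat G(\xi)=\int f_le^{i(l\psi-\xi\al)}\,d\al$ therefore gains a factor $\ep^{1/2}(l+|\xi|)^{-1}$. Hence
\[
|\hat G(\xi)|\lesssim\ep^j(l+|\xi|)^{-j}\qquad\text{for }\xi\le k_-/2\text{ and every }j .
\]
So every Sobolev norm of $PG$ is smaller than any power of $\ep/l$. On the remaining frequencies we have $h^{-2}\xi\ge h^{-1}$. Thus \eqref{smooth} gives the same conclusion for $\mathsf T_iG$.

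Finally, $D_0^iPG$ is a sum of such terms, with $G$ replaced by its $D_0$-derivatives. These have the same form as $G$. Summing over $l$ completes the proof.
\end{proof}

\subsection{Two linear equations}
In the next two lemmas all functions are independent of $\theta$, and the equations are solved with zero data at $t=-T/h$.

\begin{lemma}\label{l:transport}
Let $f\in\cO^p$ be supported in $\cC$, with $p>1$. Then the solution of $VB=f$ is supported in $\cC$, and $B\in\cO^{p-1}$, $D_0B\in\cO^p$.
\end{lemma}

\begin{proof}
In the coordinates $(y,t)$ we have $V=\pa_t$ and $\pa_y=\frac12\tau\Gamma_x\pa_\al$. The hypothesis reads $|\pa_y^jV^if|\lesssim\ep^{p+i/2-\eta}$. We integrate in $t$ and use $D_0B=f-\frac c2B_\al$.
\end{proof}

\begin{lemma}\label{l:mean}
Let $f,f'\in\cO^q$ be real, with $q\ge2$. Then the solution of
\[
D_0n+b_{0,\al}n-|\pa|\vp=f,\qquad D_0\vp+g_0n=f'
\]
lies in $C^\infty(I;H^\infty)$, and $n\in\cO^{q-1}$, $\vp_\al\in\cO^{q-1/2}$.
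\end{lemma}

\begin{proof}
Let $Y_j^2=\int g_0|\pa_\al^jn|^2+||\pa|^{1/2}\pa_\al^j\vp|^2$. In the unscaled variables, the Leibniz rule and \eqref{h4} bound $dY_j/dt$ by $C_*\sum_{l\le j}Y_l$ plus the source terms. These estimates give a smooth solution in the usual way, and the second equation shows that $\vp\in L^2$. After scaling they read
\[
\frac{dY_j}{dt}\le C_*\sum_{l\le j}h^{1+2(j-l)}Y_l+C(K)\big(\|\pa_\al^jf\|_{L^2}+\||\pa|^{1/2}\pa_\al^jf'\|_{L^2}\big).
\]
The source is $\lesssim\ep^{q-1/2+j-\eta}$, which is integrable in time. The Gronwall factor from time $t'$ is at most $e^{C_*h|t'|}\lesssim|t'|^\eta$. By induction on $j$ and \eqref{absorb}, we get $Y_j\lesssim\ep^{q-3/2+j-\eta}$.

This bound and interpolation give the claims which involve no $D_0$. The others follow by induction on the number of $D_0$-derivatives, from
\[
D_0n=H\vp_\al-b_{0,\al}n+f,\qquad D_0\vp_\al=-(g_0n)_\al-b_{0,\al}\vp_\al+f'_\al .\qedhere
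\]
\end{proof}

\section{Construction of focusing packets}\label{s:packet}

\begin{proposition}\label{p:packet}
Let $N\ge2$, let $L$ be large depending on $K$ and $N$, and let $h$ be small. Then there is a state $U_1$, admissible of order $N$, with the following properties.
\begin{enumerate}
\item $S_0(Z_{1,\al}-Z_{0,\al})=z+O(\mu)$, where $z$ is supported in $\cC$. Both $\max_\al|z|$ and $\max_\al\Im z$ differ from $\ep^{1/2}$ by at most $C_N\ep^{3/4}+C_*h^{1/2}$.
\item $\|W_1-W_0\|_{H^1}+\|R_1-R_0\|_{L^2}\le C_N\ep^{-1/4}$. At $t=-T/h$ the same bound holds for $\|Q_1-Q_0-R_0(W_1-W_0)\|_{L^2}$.
\end{enumerate}
\end{proposition}

The proof takes up this section. It is an iteration with a number of steps determined by $N$. The constants in the classes $\cO^p$ may depend on the step.

\subsection{The lifted system}
For a pair $u=(n,\vp)$ of real profiles we imitate \eqref{recover} and put
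\[
w=Z_{0,\al}(\bH+i)(|S_0|^2n),\qquad r=(1-i\bH)\vp,\qquad Ju=(\bd w,\ \bD w,\ \bd r+R_{0,\al}w).
\]
The map $J$ is linear. Lemma~\ref{l:diff}, with the exact solution $U_0$ as base, leads to the lifted defect $\cE(u)=\cL u+\cN(Ju)$, where
\begin{align*}
\cL u&=\big(\bD n+b_{0,\al}n-\bH\bd\vp,\ \ \bD\vp+g_0n\big),\\
\cN(J^1,J^2,J^3)&=\Big(\Im(\bar J^1J^2),\ \ \tfrac12|\rho|^2-\Re(\rho J^2)\Big),\qquad \rho=\frac{J^3}{Z_{0,\al}+J^1}.
\end{align*}
The function $\cN$ is smooth for $|S_0J^1|\le\frac12$ and vanishes to second order at the origin. We will always have $Ju\in\cO^{1/2}$, so this condition holds for large $L$.

Dropping the slow derivatives gives the frozen operators
\[
\cL^\fr u=\big(-\omega n_\theta-kH_\theta\vp_\theta,\ -\omega\vp_\theta+\omega cn\big),\qquad J^\fr u=(kw_\theta,\ -\omega w_\theta,\ kr_\theta).
\]
If $u\in\cO^p$ is supported in $\cC$, rules (b) and (c) give
\begin{equation}\label{slow}
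(\cL-\cL^\fr)u,\ (J-J^\fr)u\ \in\begin{cases}\cO^{p+1/2}&\text{always},\\ \cO^{p+1}&\text{if }D_0u\in\cO^{p+1}.\end{cases}
\end{equation}

On the harmonic $e^{il\theta}$, the operator $\cL^\fr$ is the matrix
\[
\begin{pmatrix}-il\omega&-|l|k\\ \omega c&-il\omega\end{pmatrix},\qquad\text{with determinant }\omega^2(|l|-l^2).
\]
It is invertible for $|l|\ge2$. For $l=1$ its range is the kernel of the functional
\[
\Pi(f,f')=f_1+\tfrac ic\,f'_1 .
\]

\subsection{The amplitude equation}
Let $\nu=k|S_0|^2$. For a complex amplitude $A(\al,t)$ supported in $\cC$, let $u[A]=(n,\vp)$ be the second order Stokes wave
\[
n=2\Re(Ae^{i\theta})+\nu\big(4\Re(A^2e^{2i\theta})-2|A|^2\big),\qquad \vp=cH_\theta n .
\]
Put $\mathsf z=\nu(H_\theta+i)n_\theta$. Then
\begin{equation}\label{Jfr}
\mathsf z=2\nu\bar Ae^{-i\theta}+8\nu^2\bar A^2e^{-2i\theta},\qquad J^\fr u[A]=\big(Z_{0,\al},\ -cZ_{0,\al},\ c|S_0|^{-2}\big)\,\mathsf z .
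\end{equation}
Substitution gives
\[
\cL^\fr u[A]+\cN(J^\fr u[A])=\Big(0,\ c^2|S_0|^{-2}\big[\nu n+\tfrac12(|1+\mathsf z|^{-2}-1)\big]\Big).
\]
The linear and quadratic terms in the square bracket cancel. What remains is
\[
8\nu^3\Re\big(|A|^2Ae^{i\theta}+3A^3e^{3i\theta}\big),
\]
plus a smooth function of $\nu Ae^{i\theta}$ which vanishes to fourth order.

We consider pairs $u=u[A]+u'$ such that
\begin{equation}\label{class}
A\in\cO^{1/2},\qquad D_0A\in\cO^{3/2},\qquad Ju'\in\cO^{3/2}.
\end{equation}
By \eqref{slow}, $J':=Ju-J^\fr u[A]$ has order $\frac32$. We decompose
\begin{equation}\label{decomp}
\cE(u)=\cG(A)+\cL u'+\cR(A,u').
\end{equation}
Here $\cG(A)\in\cO^{3/2}$ consists of the cubic term above and the part of $(\cL-\cL^\fr)u[A]$ which is linear in $A$. The remainder $\cR\in\cO^2$ consists of the quartic term, the quadratic part of $(\cL-\cL^\fr)u[A]$, and
\begin{equation}\label{Nrem}
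\cN(J^\fr u[A]+J')-\cN(J^\fr u[A]).
\end{equation}

The profile $\cG(A)$ has only odd harmonics, so its mean is zero. Put $\Omega=(g_0-\omega c)/c$. By \eqref{spread}, its resonant part $\cT(A)=\Pi\cG(A)$ is
\begin{align*}
\cT(A)&=D_0A+b_{0,\al}A+(cA)_\al+c^{-1}D_0(cA)+i\Omega A+4i\omega\nu^2|A|^2A\\
&=2\Lambda V(A/\Lambda)+i\big(\Omega+4\omega\nu^2|A|^2\big)A .
\end{align*}

We solve $\cT(A_0)=0$ explicitly. Fix $\chi\in C_c^\infty(1,2)$ with $0\le\chi\le1$ and $\chi(3/2)=1$. Set
\[
A_0=\Lambda A_*(y)e^{i\zeta},\qquad A_*(y)=\frac{g_0(0,0)^{1/2}}{2|S_0(0,0)|^2}\,y^{5/2}\chi(y),
\]
where the real phase $\zeta$ is given by
\[
2V\zeta=-\Omega-4\omega\nu^2\Lambda^2A_*^2,\qquad \zeta|_{t=-1}=0 .
\]
Since $|\pa_y^jV^{i+1}\zeta|\lesssim\ep^{1+i-\eta}$, we have $|\pa_y^j\zeta|\lesssim\ep^{-\eta}$. Thus $A_0\in\cO^{1/2}$ and $D_0A_0\in\cO^{3/2}$. The normalization of $A_*$ gives
\begin{equation}\label{size}
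\big|\,2\nu|A_0|-\chi(y)\ep^{1/2}\big|\le C_*h|t|\,\ep^{1/2}\le C_*h^{1/2}.
\end{equation}

\subsection{The iteration}

\begin{lemma}\label{l:incr}
Assume \eqref{class}, and let $p\ge\frac32$.
\begin{enumerate}
\item If $u'$ is increased by $u''$ with $Ju''\in\cO^p$, then $\cR$ changes by a term of order $p+\frac12$. If $u''$ is independent of $\theta$, the mean of this change has order $p+1$.
\item If $A$ is increased by $B\in\cO^{p-1/2}$, supported in $\cC$ and with $D_0B\in\cO^{p+1/2}$, then $\cG$ changes by a term of order $p+\frac12$, and $\cR$ by a term of order $p+1$. If also $A-A_0\in\cO^1$, then
\[
\cT(A+B)-\cT(A)-\cT'(A_0)B\in\cO^{p+1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Only \eqref{Nrem} changes. Up to terms of order $p+1$, the change is bilinear in $J^\fr u[A]\in\cO^{1/2}$ and $Ju''$, with coefficients independent of $\theta$. The first factor has mean zero by \eqref{Jfr}.

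(2) In $\cG$ and in the first two parts of $\cR$, replacing one factor $A$ by $B$ raises the order by $p-1$. In \eqref{Nrem}, the argument $J^\fr u[A]$ changes at order $p-\frac12$, and the derivative with respect to it has the order $\frac32$ of $J'$. The argument $J'$ changes at order $p+\frac12$ by \eqref{slow}, and the derivative with respect to it has order $\frac12$.

The last expression in the lemma is a sum of cubic terms. Each has a factor $B$, another factor of order $1$, and a third of order $\frac12$.
\end{proof}

\begin{lemma}\label{l:iter}
For each $p\in\{\frac32,2,\frac52,\dots\}$ there is $u=u[A]+u'$ which satisfies \eqref{class} and $A-A_0\in\cO^1$, and for which
\begin{equation}\label{Hp}
\cE(u)\in\cO^p,\qquad \langle\cE(u)\rangle\in\cO^{p+1/2},\qquad \Pi\cE(u)\in\cO^{p+1/2}.
\end{equation}
Here $u'$ is the sum of a pair of order $\frac32$ supported in $\cC$, and of a $\theta$-independent pair which vanishes at $t=-T/h$ and has $n\in\cO^1$, $\vp_\al\in\cO^{3/2}$.
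\end{lemma}

\begin{proof}
For $p=\frac32$ we take $u=u[A_0]$ and use \eqref{decomp}. To pass from $p$ to $p+\frac12$ we make three corrections. In each of them, $\cE$ denotes the current defect.

\emph{The nonresonant modes.} The pair
\[
\cE-\langle\cE\rangle-\big(2\Re(e^{i\theta}\Pi\cE),\,0\big)
\]
has order $p$, is supported in $\cC$, has mean zero, and is annihilated by $\Pi$. It therefore equals $-\cL^\fr u''$ for a real $u''\in\cO^p$ supported in $\cC$. We add $u''$ to $u'$. By \eqref{Hp}, \eqref{slow} and Lemma~\ref{l:incr}(1), the new defect has order $p+\frac12$.

\emph{The mean flow.} We solve $\cL u''=-\langle\cE\rangle$ by Lemma~\ref{l:mean}, with $q=p+\frac12$. Then $n''\in\cO^{p-1/2}$ and $\vp''_\al\in\cO^p$, so $Ju''\in\cO^p$. We add $u''$ to $u'$. By Lemma~\ref{l:incr}(1) the defect still has order $p+\frac12$, and its mean now has order $p+1$.

\emph{The amplitude.} For $B=\Lambda e^{i\zeta}B'$ we have
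\[
\cT'(A_0)B=2\Lambda e^{i\zeta}\big(VB'+4i\omega\nu^2\Lambda^2A_*^2\Re B'\big).
\]
So the equation $\cT'(A_0)B=-\Pi\cE$ is a triangular system for $\Re B'$ and $\Im B'$. Its source has order $p>1$, and its coupling coefficient has order $1$. Two applications of Lemma~\ref{l:transport} give $B\in\cO^{p-1/2}$ with $D_0B\in\cO^{p+1/2}$. We add $B$ to $A$. Since $\cG$ has mean zero, Lemma~\ref{l:incr}(2) shows that \eqref{Hp} now holds with $p+\frac12$ in place of $p$.
\end{proof}

\subsection{Return to the line}

\begin{proof}[Proof of Proposition~\ref{p:packet}]
Take $u=(n,\vp)$ from Lemma~\ref{l:iter} with $p=N+1$. From now on $w$ and $r$ denote the holomorphic functions
\[
w=Z_{0,\al}(H+i)(|S_0|^2n^\flat),\qquad r=(1-iH)\vp^\flat .
\]
We put $W_1=W_0+w$ and $Q_1=Q_0+R_0w+r$. By Lemma~\ref{l:hilbert}, the triple $(w_\al,D_0w,r_\al+R_{0,\al}w)$ equals $(Ju)^\flat$ up to negligible terms. In particular $|S_0w_\al|\le\frac12$, so $U_1$ is a smooth state.

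By Lemmas~\ref{l:diff} and \ref{l:hilbert}, its defects equal $\cE(u)^\flat$ up to negligible terms. Hence the defects and their derivatives in $\pa_\al$ and $D_0$ are bounded in $L^2$ by $C_N\ep^N$. By \eqref{smooth} the same is true of $e_1$ and $e_1'$. This proves \eqref{A3}. Part (2) follows from the definition of $\cO^{1/2}$ and the description of $u'$.

It remains to check \eqref{A1}, \eqref{A2} and part (1). Put
\[
z=2\nu\bar Ae^{-i\psi},\qquad \beta=c\bar z .
\]
For large $L$, a profile of order $\frac32$ represents a function which is $O(\mu)$, because $C_N\ep^{5/4}\le\ep$. In the same way, a profile of order $1$ represents a function which is $O(\mu^{1/2})$. This is why the constants in \eqref{A1} and \eqref{A2} do not depend on $N$. Together with \eqref{size} and \eqref{symb}, it shows that $z$ and $\beta$ are $O(\mu^{1/2})$.

Let $\rho=R_1-R_0$. Since $J'\in\cO^{3/2}$, \eqref{Jfr} gives
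\begin{equation}\label{lead}
w_\al=Z_{0,\al}z,\qquad D_0w=-cZ_{0,\al}z,\qquad \rho=c\bar Z_{0,\al}z,\qquad S_1=S_0(1-z),
\end{equation}
up to errors $O(\mu)$. This remains true with any fixed number of additional derivatives. Up to such errors, $\pa_\al$ and $D_0$ act on the multiples of $z$ in \eqref{lead} as multiplication by $-ik$ and $i\omega$. This gives \eqref{A1}. With \eqref{disp} it also gives
\[
D_0^2\beta-ig_0\beta_\al=k(g_0-\omega c)\beta+O(\mu)=O(\mu).
\]
By Lemma~\ref{l:hilbert}, $P\beta$ is negligible.

Next we compare \eqref{wwe} for $U_1$ with \eqref{wwd} for $U_0$. This gives
\begin{align*}
b_1-b_0&=S_1(\bar\rho-D_0w+e_1)=c(z+\bar z)+O(\mu),\\
i(1+a_1)S_1&=i(1+a_0)S_0-D_0\rho-(b_1-b_0)R_{1,\al}+e_1'\\
&=i(1+a_0)S_0(1-z)+O(\mu).
\end{align*}
In the last step we used \eqref{disp} and $g_0\bar Z_{0,\al}=(1+a_0)S_0$. By \eqref{lead} it follows that $a_1-a_0=O(\mu)$. Finally,
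\[
M_1=2\Re(R_{1,\al}\bar S_1)-b_{1,\al}=2\Re(cz_\al)-c(z+\bar z)_\al+O(\mu)=O(\mu).
\]
Thus $U_1$ is admissible.

The claim about $\max|z|$ follows from \eqref{size} and $A-A_0\in\cO^1$. Starting from the point where $y=3/2$, the phase $\psi$ increases by $2\pi$ over an interval of length $\lesssim\ep^{-\eta}$. On that interval $\nu A$ varies by at most $C_N\ep$. This gives the claim about $\max\Im z$.
\end{proof}

\section{Construction of overturning solutions}\label{s:over}

We now return to the original variables. The next proposition describes the effect of one packet. Its essential feature is that $\kappa$ depends only on $K$.

\begin{proposition}\label{p:step}
For each $K$ there is $\kappa\in(0,1)$ with the following property. Let $U_0$ be a regular solution on $[0,T]$ with $K(U_0)\le K$, and let $\al_0\in\R$. For all small $h$ there are a regular solution $U^h$ on $[0,T_h]$, where $T_h=T-h\kappa^{-2}$, and a point $\al_h$, such that:
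\begin{enumerate}
\item $|\log Z^h_\al-\log Z_{0,\al}|+|a^h-a_0|\le2\kappa$ on $\R\times[0,T_h]$;
\item $\vartheta^h(\al_h,T_h)\ge\vartheta_0(\al_0,T)+\kappa/2$, and $\al_h\to\al_0$ as $h\to0$;
\item $d(U^h,U_0)\to0$ uniformly on $[0,T_h]$, and $d_\gamma(U^h,U_0)\to0$ uniformly on $[0,T-\delta]$, for all $\gamma<\frac14$ and $\delta>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We translate $(\al_0,T)$ to the origin and rescale as in Section~\ref{ss:back}. Let $N=N(K)$ be given by Proposition~\ref{p:stab}. Let $U_1$ be the packet of Proposition~\ref{p:packet}, and let $U$ be the solution with the same data. We take $L$ large depending only on $K$, and put $\kappa=L^{-1/2}$. Undoing the scaling and the translation turns $U$ into $U^h$.

Since $X\le\ep^{24}$, Proposition~\ref{p:packet}(1), \eqref{A2} and Lemma~\ref{l:coef} give
\[
|\log Z_\al-\log Z_{0,\al}-z|+|a-a_0|\lesssim\mu\le\kappa^2+C_*h .
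\]
Moreover $|z|\le\kappa+C_N\kappa^{3/2}+C_*h^{1/2}$ on $I$. At $t=-L$ there is a point of $\cC$ where
\[
\Im z\ge\kappa-C_N\kappa^{3/2}-C_*h^{1/2}.
\]
In the original variables this is a point $\al_h$ within $C_*Lh$ of $\al_0$. Since $\vartheta_0$ is continuous, (1) and (2) follow when $L$ is large and $h$ is small.

For (3), first consider times in $[0,T-\delta]$. There $\mu\le(C_*+\delta^{-1})h$. By \eqref{A1}, the rescaled differences of $\log Z_\al$ and of $R$ are bounded in $W^{1,\infty}$ by a multiple of $h^{1/2}$. Undoing \eqref{scale}, we find that $d_\gamma(U^h,U_0)$ is bounded by a multiple of $h^{1/2-2\gamma}$.

On the whole interval, Proposition~\ref{p:packet}(2) and scaling give
\[
\|W^h-W_0\|_{H^1}+\|R^h-R_0\|_{L^2}\le C_*h^{3/4}.
\]
They give the same bound for $\|Q^h-Q_0\|_{L^2}$ at the initial time. The functions $Z_\al^h$, $S^h$ and $R^h$ are bounded uniformly in $h$. So, using (1), the differences of $\log Z_\al$, of $Q_\al=RZ_\al$ and of $F$ tend to zero in $L^2$, uniformly in time. Integrating the second equation in \eqref{ww} gives the same for $Q$. This proves (3).

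It remains to verify \eqref{chord}. There is $\ell>0$, depending on $U_0$, such that
\[
|Z_0(\al,t)-Z_0(\al',t)|\ge\frac{|\al-\al'|}{2K}\qquad\text{for }|\al-\al'|\le\ell .
\]
By (1) we have $|Z_\al^h-Z_{0,\al}|\le K(e^{2\kappa}-1)$, which is at most $1/(4K)$ if $L$ is large. This settles the case $|\al-\al'|\le\ell$. For $|\al-\al'|\ge\ell$ we use \eqref{chord} for $U_0$ and the uniform convergence of $W^h$ to $W_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Put $\Theta'=\Theta+|\vartheta_0(\al_0,T)|$ and
\[
K=\big(K(U_0)+4\Theta'+2\big)e^{4\Theta'+2}.
\]
Let $\kappa=\kappa(K)$ be given by Proposition~\ref{p:step}, and let $j_0=\lceil2\Theta'/\kappa\rceil$. We apply that proposition $j_0$ times. Each application uses the solution, the final time and the point produced by the previous one.

By (1), the total change of $\log|S|$ and of $a$ is at most $2\kappa j_0\le4\Theta'+2$. So the control parameter never exceeds $K$, and the same $\kappa$ serves at every step. By (2), the final angle is at least $\vartheta_0(\al_0,T)+j_0\kappa/2\ge\Theta$.

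At each step we take $h$ so small that the point and the final time move by less than $\delta/j_0$, and both distances in (3) are less than $\delta/j_0$. The remaining assertions follow from the triangle inequality.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:small}]
Part (1) is Theorem~\ref{t:main} with $U_0=0$, $T=1$ and a smaller $\delta$. For these data, the norms $\|W_\al\|_{L^\infty}$ and $\||\pa|^{1/2}R\|_{L^\infty}$ are as small as we please. They are invariant under \eqref{scale}. All the other seminorms in (2) are finite, and \eqref{scale} multiplies them by positive powers of $h$. Rescaling with small $h$ gives (2).
\end{proof}

\section{Singular solutions as limits of regular solutions}\label{s:limit}

\begin{proof}[Proof of Theorem~\ref{t:sing}]
Choose exponents $\gamma_j\ge\gamma$ increasing to $\frac14$. We start from $U^0=0$ on $[0,T_0]$, with $T_0=1$. Given $U^{j-1}$, we apply Theorem~\ref{t:main} with exponent $\gamma_j$, angle $j+2$ and a tolerance $\delta_j$. This yields a regular solution $U^j$ on $[0,T_j]$.

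By continuity there are an interval $I_j$ and $\tau_j>0$ such that
\[
\vartheta^j\ge j+1\qquad\text{on }I_j\times[T_j-\tau_j,T_j].
\]
There is also $\sigma_j>0$ such that changing $\log Z^j_\al$ uniformly by at most $\sigma_j$ preserves \eqref{chord}. We choose the tolerances inductively so that
\[
\sum_{i\ge1}\delta_i\le\tfrac12\min(\delta,1),\qquad \sum_{i>j}\delta_i<\min\big(\tau_j,\ |I_j|^{1/2},\ \sigma_j\big)\quad\text{for all }j\ge1 .
\]
Then $T_j$ decreases to some $T_*\in[\frac12,1)$, and $T_*>T_j-\tau_j$ for every $j$.

Fix $t_0<T_*$ and $\gamma'<\frac14$. For all large $i$ we have $t_0\le T_{i-1}-\delta_i$ and $\gamma'\le\gamma_i$. Hence $U^j$ converges in $d+d_{\gamma'}$, uniformly on $[0,t_0]$. The limit $U$ satisfies \eqref{chord} on $[0,t_0]$, by the choice of $\sigma_j$. Its data satisfy the stated bound.

The projection $P$ is bounded on $L^2\cap C^{\gamma'}$. So every term in \eqref{ww} converges uniformly on $\R\times[0,t_0]$, and $U$ is a $C^1$ solution.

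Finally, let $T_j-\tau_j<t<T_*$. Then
\[
\|\vartheta(t)-\vartheta^j(t)\|_{L^2}\le\sum_{i>j}\delta_i<|I_j|^{1/2}.
\]
The mean of $\vartheta(t)$ over $I_j$ is therefore at least $j$. Since $j$ is arbitrary, $\sup_\al\vartheta(\al,t)\to\infty$ as $t\uparrow T_*$.
\end{proof}

\end{document}
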